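\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\newcommand{\fr}{\mathfrak}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Einstein metrics on torus bundles]{Invariant Einstein metrics on
homogeneous torus bundles and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which principal torus bundles over a compact homogeneous space admit an
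invariant Einstein metric. This is the central point in a problem of B\"ohm and
Kerr, who ask whether the classification of compact homogeneous Einstein spaces
of bounded dimension is a finite problem. We allow an arbitrary scalar product on
the fibre, compute the Ricci tensor, and eliminate this scalar product from the
Einstein equation. We obtain a family of $20$-dimensional circle bundles in which
existence and non-existence both hold on intervals of slopes, and families of
torus bundles whose Einstein members correspond to the rational symmetric
orthogonal matrices with zero diagonal. We deduce that, in one fixed dimension,
no algorithm decides whether a given linear family of torus bundles has an
Einstein member. Finally, we show that deciding whether a given homogeneous space
carries a $T^6$-bundle with an invariant Einstein metric is equivalent to
Hilbert's tenth problem over $\Q$.
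\end{abstract}

\maketitle

\section{Introduction}

An Einstein metric is a Riemannian metric $g$ with $\Ric_g=\lambda g$ for a real
constant $\lambda$. The standard reference is \cite{Be}. For invariant metrics on
a compact homogeneous space $G/H$ the Einstein equation is algebraic, and general
existence theorems were proved in \cite{WZ1}, \cite{BWZ} and \cite{Bo1}. The
equation may also have no solution (\cite{WZ1}, \cite{PS}, \cite{Bo2}). The
compact simply connected homogeneous spaces which admit an invariant Einstein
metric are known only up to dimension $12$ (\cite{BK1}).

The list of open problems of C.~B\"ohm and M.~Kerr begins as follows
(\cite[Problem 1]{BK2}): show that, for every $n_0$, it is a finite problem to
determine which compact simply connected homogeneous spaces $G/H$ of dimension at
most $n_0$ admit a $G$-invariant Einstein metric. Here $G/H$ is a canonical
presentation, that is, $G$ is semisimple and no simple factor of $H$ projects onto
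a simple factor of $G$. In bounded dimension there are finitely many choices for
$G$ and for the semisimple part $H_{s}$ of $H$. The centre of $H$, however, may be
any subtorus of a maximal torus $A$ of $N_G(H_s)/H_s$. Thus one has to deal with
infinite families of principal torus bundles over $G/H_sA$. B\"ohm and Kerr point
out that the problem would be solved if existence did not depend on the subtorus.

This independence holds for the Aloff--Wallach spaces (\cite{W}), for the bundles
over products of K\"ahler--Einstein manifolds studied by M.~Wang and W.~Ziller
(\cite{WZ2}), and whenever B\"ohm's simplicial complex is not contractible
(\cite{Bo1}). It was known that special members of a family, which have more
invariant metrics than the others, can behave differently
(\cite[Example 5.13]{Bo2}). A.~Krishnan, V.~Wolff and M.~Zarei \cite{KWZ} recently
studied the members of \emph{submersion type}, on which every $G$-invariant metric
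is also right $A$-invariant. They proved that these members are generic and that
their Einstein metrics form a precompact set. They single out as a key question
whether existence depends on the member or only on the family.

In this paper we show that existence depends on the member, even among generic
members, and that this dependence can encode any Diophantine equation.

The starting point is the method of A.~Arvanitoyeorgos, Y.~Sakane and M.~Statha
\cite{ASS} for $\SU(N)$ and the complex Stiefel manifolds. They allow an arbitrary
scalar product on the two-dimensional centre of a subalgebra, split the Ricci
tensor into a non-diagonal part on this centre and a diagonal part, and solve
first for the variables which occur linearly. We do this for a centre of any
dimension. As in \cite{WZ2}, the equations on the centre then determine the scalar
product. What remains of it in the diagonal equations is the diagonal of an
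orthogonal projection. We choose a base for which the diagonal equations give an
upper bound for the trace of this projection, with a sum of squares as the error
term. For the bundles which attain the bound, the Einstein condition becomes an
explicit system of equations in the Euler classes.

Our first two results are classifications. All spaces in them are canonical
presentations of submersion type.

\begin{theorem}\label{T1}
For coprime integers $a\neq0$ and $b$ consider the $20$-dimensional space
\[
M_{a,b}=\bigl(\SU(5)\times\SU(2)\bigr)/\bigl(\SO(3)\cdot\SU(2)\cdot\U(1)_{a,b}\bigr)
\]
of Subsection {\rm\ref{s20}}. There is a constant $c>0$ such that $M_{a,b}$ admits
an invariant Einstein metric if and only if $|a|\le c\,|b|$.
\end{theorem}

Now let
\[
F_0=\bigl(\SU(14)\times\SU(14)\bigr)/
\bigl(\Delta\SU(12)\cdot\SU(2)^2\cdot\U(1)^2\bigr).
\]
Then $H^2(F_0^k;\Q)=\Q^{2k}$. For a subspace $E\subset\Q^{2k}$ let $M_E$ be the
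simply connected principal torus bundle over $F_0^k$ whose Euler classes span $E$.

\begin{theorem}\label{T2}
Let $\dim E\ge k$. Then $M_E$ admits an invariant Einstein metric if and only if
$\dim E=k$ and all diagonal entries of the orthogonal projection onto $E$ are equal
to $1/2$. In this case the metric is unique up to scale.
\end{theorem}

The next two results concern the problem of B\"ohm and Kerr.

\begin{theorem}\label{T3}
Let $\mathcal S\subset\Z$ be recursively enumerable. There are a compact simply
connected homogeneous space $F=G/K$, classes $\omega,\omega'\in H^2(F;\Z)$ and a
subgroup $\Lambda\subset H^2(F;\Z)$ with the following property. An integer $a$
lies in $\mathcal S$ if and only if some principal $T^6$-bundle over $F$, with
linearly independent Euler classes
\[
e_1\in\omega+a\omega'+\Lambda,\qquad e_2,\dots,e_6\in\Lambda,
\]
admits a $G$-invariant Einstein metric. In particular, for a suitable $F$ no
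algorithm decides for which $a$ such a bundle exists.
\end{theorem}

\begin{theorem}\label{T4}
From a polynomial $f\in\Z[t_1,\dots,t_m]$ one can construct a compact simply
connected homogeneous space $F=G/K$, such that some simply connected principal
$T^6$-bundle over $F$ admits a $G$-invariant Einstein metric if and only if $f$ has
a rational zero. The problem of deciding whether a given $F$ carries such a bundle
is equivalent to Hilbert's tenth problem over $\Q$.
\end{theorem}

A recent preprint \cite{O} proves that Hilbert's tenth problem over $\Q$ is
undecidable. By that result, so is the problem in Theorem \ref{T4}. None of our
proofs uses \cite{O}.

The words ``finite problem'' are not defined formally in \cite{BK2}, so we say what
is settled. In the weakest sense the classification is finite: by Tarski's theorem,
the Einstein members of each family are described by finitely many polynomial
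inequalities (Proposition \ref{tarski}). The reduction to finitely many generic and
special cases, which is the one discussed in \cite{BK2} and \cite{KWZ}, is
impossible. By Theorem \ref{T1} it fails in dimension $20$, where existence and
non-existence both hold on open sets of slopes. In a larger fixed dimension, by
Theorem \ref{T3}, no finite list of linear equations, linear inequalities and
congruences in the Euler classes describes the answer, and no algorithm can tell
which linear families have an Einstein member. As in \cite{BK2}, all statements
concern metrics which are invariant under the given group $G$.

Bases similar to ours occur in the non-existence results of \cite{PS} and
\cite{Bo2} and, with diagonally embedded isotropy, in \cite{LW}. Encoding
equations by vectors of equal length is an idea from the universality theorems for
linkages (\cite{KM}). Undecidability results of a different kind for Riemannian
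functionals can be found in \cite{NW}.

\section{The Ricci tensor of a compact homogeneous space}

Throughout, $G$ is a compact, simply connected, semisimple Lie group, and $B$ is
minus the Killing form of its Lie algebra $\fr g$. Let $K\subset G$ be a closed
connected subgroup and let $\fr n$ be the $B$-orthogonal complement of $\fr k$.
Invariant metrics $g$ on $G/K$ correspond to $\Ad(K)$-invariant scalar products on
$\fr n$. For a $g$-orthonormal basis $\{X_i\}$ of $\fr n$ we have
(\cite[7.38]{Be})
\begin{equation}\label{ric}
\Ric(X,X)=\frac12B(X,X)-\frac12\sum_i\bigl|[X,X_i]_{\fr n}\bigr|_g^2
+\frac14\sum_{i,j}g([X_i,X_j]_{\fr n},X)^2 .
\end{equation}

Suppose that $\fr n=\fr n_1\oplus\dots\oplus\fr n_q$, where the $\fr n_j$ are
pairwise inequivalent irreducible modules of dimension $d_j$. Put
$[ijk]=\sum B([e,e'],e'')^2$, where $e,e',e''$ run through $B$-orthonormal bases of
$\fr n_i,\fr n_j,\fr n_k$. These numbers are symmetric in $i,j,k$.

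\begin{lemma}[\cite{PS}]\label{diag}
The Ricci tensor of the metric $\sum_j x_jB|_{\fr n_j}$ is
$\sum_j r_jx_jB|_{\fr n_j}$, where
\[
r_k=\frac1{2x_k}+\frac1{4d_k}\sum_{i,j}[ijk]\frac{x_k}{x_ix_j}
-\frac1{2d_k}\sum_{i,j}[ijk]\frac{x_j}{x_kx_i}.
\]
\end{lemma}

To compute the numbers $[ijk]$ we only need the following fact. Write
$\fr{su}(n+m)=\fr{s}(\fr u(n)\oplus\fr u(m))\oplus\fr m$. The Killing form of
$\fr{su}(n)$ is $n/(n+m)$ times the restriction of that of $\fr{su}(n+m)$. Hence,
for a $B$-unit vector $X\in\fr{su}(n)$ and a $B$-orthonormal basis $\{e\}$ of
$\fr m$,
\begin{equation}\label{ratio}
\sum_e B([X,e],[X,e])=\frac m{n+m}.
\end{equation}

\section{Invariant metrics on homogeneous torus bundles}

\subsection{Decomposition of the tangent space}
Let $F=G/K$ be as in Section 2, and write $\fr k=\fr k_s\oplus\fr z$, where
$\fr k_s$ is semisimple and $\fr z$ is the centre. Since $G$ is simply connected,
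$H^2(F;\Z)$ is the group of characters of $K$. Let $Z_1,\dots,Z_b$ be a basis of
$\fr z$ such that each $\ad Z_j$ has its eigenvalues in $\sqrt{-1}\,\Z$. By
differentiating characters we identify
\[
H^2(F;\Q)=\{\varphi\in\fr z^*:\varphi(Z_j)\in\Q\text{ for all }j\}=\Q^b .
\]
For a subspace $E\subset H^2(F;\Q)$ of dimension $\ell$ put
\[
\fr h_E=\fr k_s\oplus\{Z\in\fr z:\varphi(Z)=0\text{ for all }\varphi\in E\}.
\]
The connected subgroup $H_E$ with this Lie algebra is closed, and $M_E=G/H_E$ is a
simply connected principal $T^\ell$-bundle over $F$ whose Euler classes span $E$.
Conversely, a principal $T^\ell$-bundle with linearly independent Euler classes
$e_1,\dots,e_\ell$ has total space $G/H'$, where $H'$ is the common kernel of the
corresponding characters. Its universal cover is $M_E$, with $E$ spanned by the
$e_i$.

For $E_0\subset H^2(F;\Q)$ we have $H^2(M_{E_0};\Q)=H^2(F;\Q)/E_0$. The simply
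connected principal torus bundles over $M_{E_0}$ are the spaces $M_E$ with
$E\supset E_0$.

Let $\fr t\subset\fr z$ be the $B$-orthogonal complement of $\fr h_E$ in $\fr k$.
Restriction to $\fr t$ identifies $E_\R=E\otimes\R$ with $\fr t^*$. The tangent
space of $M_E$ is
\[
\fr t\oplus\fr n_1\oplus\dots\oplus\fr n_q ,
\]
where the $\fr n_j$ are irreducible $\Ad(K)$-modules. By Schur's lemma,
$\ad Z|_{\fr n_j}=B(\zeta_j,Z)J_j$ for $Z\in\fr z$. Here $\zeta_j\in\fr z$, and
$J_j$ is an orthogonal complex structure on $\fr n_j$. If $\fr z$ acts trivially on
$\fr n_j$, we set $\zeta_j=0$ and $J_j=0$. The $\zeta_j$ span $\fr z$, because
$\fr g$ has no centre. The invariance of $B$ gives
\begin{equation}\label{br}
[X,Y]_{\fr z}=B(J_jX,Y)\,\zeta_j\quad(X,Y\in\fr n_j),\qquad
[\fr n_i,\fr n_j]\perp\fr z\quad(i\ne j).
\end{equation}

\subsection{The invariant scalar products}
In Sections 4 and 5 we assume that $E\neq0$ and that

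\smallskip
\noindent
$(*)$\quad the $\fr n_j$ are non-trivial, irreducible and pairwise inequivalent as
$\Ad(H_E)$-modules.

\smallskip
\noindent
Then \emph{every} $G$-invariant metric on $M_E$ has the form
\begin{equation}\label{metric}
g=\beta+x_1B|_{\fr n_1}+\dots+x_qB|_{\fr n_q},\qquad x_j>0,
\end{equation}
where $\beta$ is an arbitrary scalar product on $\fr t$. These metrics are
$\Ad(K)$-invariant, so they descend to the finite quotients $G/H'$ above. Hence
$G/H'$ admits an invariant Einstein metric if and only if $M_E$ does.

\section{The Ricci tensor of the torus bundles}

Let $r_j=r_j(x)$ be the Ricci components of the metric $\sum x_jB|_{\fr n_j}$ on
$F$, and let $\zeta_j'$ be the $\fr t$-component of $\zeta_j$.

\begin{lemma}\label{ricE}
For the metric \eqref{metric} we have $\Ric(\fr t,\fr n)=0$,
$\Ric(\fr n_i,\fr n_j)=0$ for $i\neq j$, and
\begin{align}
\Ric(U,U)&=\frac14\sum_j\frac{d_j}{x_j^2}\,\beta(\zeta_j',U)^2
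\qquad(U\in\fr t),\label{centre}\\
\Ric|_{\fr n_j}&=\Bigl(r_j-\frac{\beta(\zeta_j',\zeta_j')}{2x_j^2}\Bigr)
g|_{\fr n_j}.\label{hor}
\end{align}
\end{lemma}

\begin{proof}
The mixed terms vanish by $(*)$. The map $M_E\to F$ is a Riemannian submersion with
flat, totally geodesic fibres (\cite[9.80]{Be}). Up to sign, its O'Neill tensor is
$\frac12[X,Y]_{\fr t}$. For a $g$-orthonormal basis $\{X_i\}$ of $\fr n$ and
$X\in\fr n$, O'Neill's formulas (\cite[9.36]{Be}) read
\begin{align*}
\Ric(U,U)&=\frac14\sum_{i,i'}\beta([X_i,X_{i'}]_{\fr t},U)^2,\\
\Ric(X,X)&=\Ric_F(X,X)-\frac12\sum_i\bigl|[X,X_i]_{\fr t}\bigr|_\beta^2 .
\end{align*}
It remains to substitute \eqref{br}.
\end{proof}

\subsection{The equation on the centre}
Define a linear map
\begin{equation}\label{L}
L_x:E_\R\to\R^q,\qquad
L_x\varphi=\Bigl(\frac{\sqrt{d_j}}{x_j}\,\varphi(\zeta_j)\Bigr)_{1\le j\le q}.
\end{equation}
It is injective, since the $\zeta_j$ span $\fr z$. Let $\beta^*$ be the scalar
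product on $\fr t^*=E_\R$ dual to $\beta$. If $\varphi=\beta(U,\cdot)$, then
$\beta(\zeta_j',U)=\varphi(\zeta_j)$ and $\beta(U,U)=\beta^*(\varphi,\varphi)$. By
\eqref{centre}, the equation $\Ric|_{\fr t}=\lambda\beta$ is therefore equivalent to
\begin{equation}\label{beta}
4\lambda\,\beta^*(\varphi,\varphi)=|L_x\varphi|^2\qquad(\varphi\in E_\R).
\end{equation}
This equation is linear in $\beta^*$. It forces $\lambda>0$, and for given $x$ and
$\lambda>0$ it has exactly one solution, which is positive definite.

\subsection{The diagonal equations}
Let $\theta_1,\dots,\theta_q$ be the diagonal entries of the orthogonal projection
of $\R^q$ onto $L_x(E_\R)$. They depend on $x$ and $E$, and
\begin{equation}\label{trace}
\theta_1+\dots+\theta_q=\dim E .
\end{equation}

\begin{prop}\label{reduce}
Assume $(*)$. The invariant Einstein metrics on $M_E$ correspond bijectively to the
positive solutions $(x,\lambda)$ of the system
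\begin{equation}\label{sys}
r_j(x)=\lambda\Bigl(1+\frac{2\theta_j}{d_j}\Bigr),\qquad j=1,\dots,q .
\end{equation}
\end{prop}

\begin{proof}
Let $\beta$ satisfy \eqref{beta}, and let $\{\varphi_i\}$ be a
$\beta^*$-orthonormal basis of $E_\R$. The vectors $L_x\varphi_i/(2\sqrt\lambda)$
form an orthonormal basis of $L_x(E_\R)$. Hence
\[
\theta_j=\frac{d_j}{4\lambda x_j^2}\sum_i\varphi_i(\zeta_j)^2
=\frac{d_j}{4\lambda x_j^2}\,\beta(\zeta_j',\zeta_j').
\]
By \eqref{hor}, the equation $\Ric=\lambda g$ on $\fr n_j$ becomes \eqref{sys}.
\end{proof}

\section{Einstein metrics on two families of torus bundles}

\subsection{Circle bundles of dimension $20$}\label{s20}
Let $G=\SU(5)\times\SU(2)$ and
$\fr k=\fr{so}(3)\oplus\fr{su}(2)\oplus\R Z_1\oplus\R Z_2$. Here
$\fr{so}(3)\oplus\fr{su}(2)$ is embedded in $\fr{su}(5)$ by diagonal blocks, and
\[
Z_1=\sqrt{-1}\diag(2,2,2,-3,-3)\in\fr{su}(5),\qquad
Z_2=\sqrt{-1}\diag(1,-1)\in\fr{su}(2),
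\]
with $Z_2$ in the second factor of $\fr g$. We have
$\fr n=\fr p\oplus\fr m_1\oplus\fr m_2$, where $\fr p$ is the complement of
$\fr{so}(3)$ in $\fr{su}(3)$, $\fr m_1=\R^3\otimes\C^2$ is the off-diagonal block of
$\fr{su}(5)$, and $\fr m_2$ is the tangent space of $\SU(2)/\U(1)$. The dimensions
are $5$, $12$ and $2$.

Put $M_{a,b}=M_E$ for $E=\Q\,(a,b)$. Thus $\U(1)_{a,b}$ is generated by
$bZ_1-aZ_2$. The modules $\fr p$ and $\fr m_1$ are irreducible under
$\SO(3)\cdot\SU(2)$, and $\U(1)_{a,b}$ acts non-trivially on $\fr m_2$ because
$a\ne0$. So $(*)$ holds.

Denote the coefficients of the metric on $\fr p,\fr m_1,\fr m_2$ by $y,x_1,x_2$, and
put $s=y/x_1$. The only non-zero structure constant is
$[\fr p\,\fr m_1\fr m_1]=5\cdot\frac25=2$, by \eqref{ratio}. Lemma \ref{diag} gives
\[
y\,r_{\fr p}=\frac{3+s^2}{10},\qquad y\,r_1=\frac{6s-s^2}{12},\qquad
r_2=\frac1{2x_2}.
\]
The image of $L_x$ is spanned by $(0,\,c_1a/x_1,\,c_2b/x_2)$, with non-zero
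constants $c_1,c_2$ independent of $a,b$ and $x$. Hence $\theta_{\fr p}=0$,
$\theta_1=\theta>0$ and $\theta_2=1-\theta$, and the system \eqref{sys} is
\[
r_{\fr p}=\lambda,\qquad r_1=\lambda\Bigl(1+\frac\theta6\Bigr),\qquad
r_2=\lambda(2-\theta).
\]
These equations are equivalent to
\begin{equation}\label{three}
y\lambda=\frac{3+s^2}{10},\qquad
\theta=\frac{-11s^2+30s-18}{3+s^2},\qquad
\frac{x_2}{x_1}=\frac{5s}{(3+s^2)(2-\theta)}.
\end{equation}
The function $\theta(s)$ defined by the second equation is positive exactly on the
open interval $I$ with endpoints $(15\pm3\sqrt3)/11$. It is always less than $1$,
because $12s^2-30s+21$ has no real root. Therefore $b\neq0$, and the definition of
$\theta$ reads
\[
\frac{\theta}{1-\theta}=\Bigl(\frac{c_1\,a\,x_2}{c_2\,b\,x_1}\Bigr)^2 .
\]
Together with \eqref{three} this gives
\[
\frac{a^2}{b^2}=\psi(s),\qquad
\psi(s)=\frac{c_2^2}{c_1^2}\cdot
\frac{\theta(s)\,(2-\theta(s))^2\,(3+s^2)^2}{25\,s^2\,(1-\theta(s))}.
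\]
Conversely, if $s\in I$ satisfies this equation, then \eqref{three} with $y=1$
defines a positive solution of \eqref{sys}. The function $\psi$ is continuous on the
closure of $I$, positive on $I$, and zero at the endpoints. So $\psi(I)=(0,c^2]$ for
some $c>0$. This proves Theorem \ref{T1}.\qed

\subsection{Torus bundles over $F_0^k$}
Let $F_0=G_0/K_0$, where $G_0=\SU(14)\times\SU(14)$ and
\[
\fr k_0=\Delta\fr{su}(12)\oplus\fr{su}(2)\oplus\fr{su}(2)\oplus\R Z_1\oplus\R Z_2 .
\]
The algebra $\fr{su}(12)$ is embedded diagonally in the two upper left blocks, and
the two copies of $\fr{su}(2)$ are the lower right blocks. The vector $Z_j$ is
$\sqrt{-1}\diag(I_{12},-6I_2)$ in the $j$-th factor. The tangent space of $F_0$ is
$\fr p\oplus\fr m_1\oplus\fr m_2$, where
\[
\fr p=\{(X,-X):X\in\fr{su}(12)\}
\]
and $\fr m_j\cong\C^{12}\otimes\C^2$ is the off-diagonal block of the $j$-th factor.
The dimensions are $143$, $48$ and $48$. These modules are non-trivial and
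irreducible under the semisimple part of $K_0$. They are pairwise inequivalent,
since the $j$-th copy of $\SU(2)$ acts only on $\fr m_j$.

\begin{lemma}\label{sos}
Let $y,x_1,x_2$ be the coefficients of an invariant metric on $F_0$, and put
$s_j=y/x_j$. Then
\begin{equation}\label{square}
r_1+r_2-\frac{49}{24}\,r_{\fr p}
=-\frac1{7y}\Bigl(\bigl(s_1-\tfrac74\bigr)^2+\bigl(s_2-\tfrac74\bigr)^2\Bigr).
\end{equation}
If $s_1=s_2=7/4$, then $y\,r_{\fr p}=241/448$ and
$r_1=r_2=\frac{49}{48}\,r_{\fr p}$.
\end{lemma}

\begin{proof}
We have $[\fr p,\fr p]\subset\fr k_0$, $[\fr m_j,\fr m_j]\subset\fr k_0\oplus\fr p$
and $[\fr m_1,\fr m_2]=0$. The unit vectors of $\fr p$ are $(X,-X)/\sqrt2$, with $X$
a unit vector of $\fr{su}(12)\subset\fr{su}(14)$. By \eqref{ratio}, the only
non-zero structure constants are
$[\fr p\,\fr m_j\fr m_j]=143\cdot\frac12\cdot\frac2{14}=\frac{143}{14}$. Lemma
\ref{diag} gives
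\[
y\,r_{\fr p}=\frac37+\frac{s_1^2+s_2^2}{56},\qquad
y\,r_j=\frac{s_j}2-\frac{143}{1344}\,s_j^2 .
\]
Since $\frac{143}{1344}+\frac{49}{24\cdot56}=\frac17$, we obtain
\[
y\Bigl(r_1+r_2-\frac{49}{24}\,r_{\fr p}\Bigr)
=\sum_{j=1}^2\Bigl(\frac{s_j}2-\frac{s_j^2}7-\frac7{16}\Bigr),
\]
which is \eqref{square}. The last assertion follows by substitution.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{T2}}]
The tangent space of $F_0^k$ is the sum of modules $\fr p_1,\dots,\fr p_k$ and
$\fr m_1,\dots,\fr m_{2k}$. Condition $(*)$ holds for every $E$. We identify
$H^2(F_0^k;\Q)$ with $\Q^{2k}$ by means of $Z_1,\dots,Z_{2k}$. The centre acts
trivially on $\fr p_i$, and the vector $\zeta_j$ of $\fr m_j$ is a non-zero multiple
of $Z_j$, with a factor independent of $j$. Thus \eqref{sys} becomes
\begin{equation}\label{sys2}
r_{\fr p_i}=\lambda\quad(1\le i\le k),\qquad
r_j=\lambda\Bigl(1+\frac{\theta_j}{24}\Bigr)\quad(1\le j\le2k).
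\end{equation}

Suppose that \eqref{sys2} holds. Let $y_i$ be the coefficient of $\fr p_i$, and put
$s_j=y_i/x_j$ for $j=2i-1,2i$. We add the identities \eqref{square} for the $k$
factors and use \eqref{trace}. The result is
\[
\frac{\lambda}{24}\,(\dim E-k)
=-\sum_{i=1}^k\frac1{7y_i}
\Bigl(\bigl(s_{2i-1}-\tfrac74\bigr)^2+\bigl(s_{2i}-\tfrac74\bigr)^2\Bigr).
\]
As $\lambda>0$ and $\dim E\ge k$, we conclude that $\dim E=k$ and that all
$s_j=7/4$. Lemma \ref{sos} and \eqref{sys2} now give
\begin{equation}\label{sol}
y_i=\frac{241}{448\,\lambda},\qquad x_j=\frac47\,y_i,\qquad\theta_j=\frac12 .
\end{equation}
In particular the metric is determined by $\lambda$, and all $x_j$ are equal. By
\eqref{L}, the $\theta_j$ are then the diagonal entries of the orthogonal projection
of $\R^{2k}$ onto $E_\R$. So these entries are equal to $1/2$.

Conversely, if they are equal to $1/2$, then \eqref{sol} solves \eqref{sys2}.
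\end{proof}

\begin{remark}
Passing from the projection $P$ to the reflection $2P-I$, we see that the Einstein
$T^k$-bundles $M_E$ over $F_0^k$ correspond bijectively to the rational symmetric
orthogonal $2k\times2k$ matrices with zero diagonal. These bundles have dimension
$240k$. For $k=1$ only the Euler classes proportional to $(1,\pm1)$ occur, although
all the circle bundles have the same isotropy decomposition.
\end{remark}

\section{Einstein torus bundles and Diophantine equations}

We call a subspace $V\subset\Q^N$ \emph{balanced} if the diagonal entries of the
orthogonal projection onto $V$ are all equal, and hence equal to $\dim V/N$. By
Theorem \ref{T2}, for $E\subset\Q^{2k}$ of dimension $k$ the space $M_E$ admits an
invariant Einstein metric exactly when $E$ is balanced.

\subsection{Balanced subspaces and polynomial equations}
Let $\Sigma$ be a finite system of equations in $z_0,\dots,z_n$, each of which has
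one of the forms
\begin{equation}\label{forms}
\sum_\alpha c_\alpha z_\alpha=0\quad(c_\alpha\in\Z),\qquad
z_\alpha z_\beta=z_\gamma z_\delta .
\end{equation}
By a \emph{solution} we mean a rational solution with $z_0=1$. The standard basis of
$\Q^6$ is denoted by $\ep_1,\dots,\ep_6$.

\begin{lemma}\label{link}
From $\Sigma$ one can construct integers $\nu$ and $N$, with $6\mid N$, and an
injective linear map $\Phi:\Q^\nu\to\Q^N$ with the following properties. For a
rational $6\times\nu$ matrix $A$, denote its first $6+n$ columns by
$u_1,\dots,u_6,X_1,\dots,X_n$, and let $V_A$ be the image of its row space under
$\Phi$.
\begin{enumerate}
\item If $A$ has rank $6$ and $V_A$ is balanced, then $u_1,\dots,u_6$ is a basis of
$\Q^6$, and $X_\alpha=z_\alpha u_1$ for a solution $z$ of $\Sigma$.
\item Let $z$ be a solution with all $|z_\alpha|\le1$, and let $D$ be a positive
integer with all $Dz_\alpha\in\Z$. Then there is an integer matrix $A$ with
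$u_i=D\ep_i$ and $X_\alpha=Dz_\alpha\ep_1$, such that $V_A$ is balanced.
\end{enumerate}
\end{lemma}

\begin{proof}
The columns of $A$ will be the values of $\nu$ vector unknowns. We begin with the
unknowns $u_1,\dots,u_6$ and $X_\alpha,Y_\alpha$ $(1\le\alpha\le n)$, and we put
$X_0=u_1$, $Y_0=u_2$. Consider the following pairs $(p,q)$ of linear combinations of
them:
\begin{itemize}
\item[(a)] $(u_i,u_j)$ for $i<j$;
\item[(b)] $(X_\alpha,u_i)$ for $i\ne1$, $(Y_\alpha,u_i)$ for $i\ne2$, and
$(X_\alpha+Y_\alpha,u_1-u_2)$, where $1\le\alpha\le n$;
\item[(c)] $(\sum c_\alpha X_\alpha,u_1)$ for each linear equation of $\Sigma$;
\item[(d)] $(X_\alpha+Y_\gamma,X_\beta-Y_\delta)$ for each equation
$z_\alpha z_\beta=z_\gamma z_\delta$ of $\Sigma$.
\end{itemize}
For each pair we introduce a new unknown $w$. Let $\mathcal L$ be the list which
consists of $2u_1,\dots,2u_6$ and, for each pair, of the four expressions
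$p\pm q\pm w$. Let $\Gamma$ be the group of signed permutation matrices of size $6$.
For each entry $v$ of $\mathcal L$ and each $\sigma\in\Gamma\setminus\{1\}$ we
introduce one more unknown $v^\sigma$.

Let $v_1,\dots,v_N$ be the entries of $\mathcal L$ followed by all the $v^\sigma$.
Then $N=|\Gamma|\,|\mathcal L|$ is divisible by $6$. The $v_j$ are linear forms in
the unknowns, and we take them as the components of $\Phi$. Each unknown is a linear
combination of the $v_j$, so $\Phi$ is injective.

Let $A$ have rank $6$. Then $V_A$ is the row space of the matrix with columns
$v_1,\dots,v_N$. Put $R=\sum_jv_jv_j^t$, which is positive definite. The $j$-th
diagonal entry of the projection onto $V_A$ is $v_j^tR^{-1}v_j$. Thus $V_A$ is
balanced if and only if all the $v_j$ have the same length for the rational scalar
product $\langle v,v'\rangle=v^tR^{-1}v'$. This common length is then positive.

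(1) For each pair $(p,q)$ we have
\[
8\langle p,q\rangle=|p+q+w|^2+|p+q-w|^2-|p-q+w|^2-|p-q-w|^2=0 .
\]
By (a), the $u_i$ form an orthogonal basis, and they have equal lengths. By (b),
$X_\alpha=z_\alpha u_1$ and $Y_\alpha=z_\alpha u_2$ with the same $z_\alpha\in\Q$.
This also holds for $\alpha=0$, with $z_0=1$. By (c) and (d), $z$ is a solution of
$\Sigma$.

(2) Put $u_i=D\ep_i$, $X_\alpha=Dz_\alpha\ep_1$ and $Y_\alpha=Dz_\alpha\ep_2$, and
use the standard scalar product of $\Q^6$. In each pair, $p$ and $q$ are orthogonal
integer vectors in a common coordinate plane, and $|p|^2+|q|^2\le4D^2$. By
Lagrange's four square theorem there is an integer vector $w$, supported in the
other four coordinates, with $|w|^2=4D^2-|p|^2-|q|^2$. Then every entry of
$\mathcal L$ has length $2D$. Put $v^\sigma=\sigma v$. Now all the $v_j$ have length
$2D$, and $R$ commutes with $\Gamma$, so $R$ is a scalar matrix. Hence $V_A$ is
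balanced.
\end{proof}

A torus bundle over a fixed base corresponds to a subspace which \emph{contains} a
given one, whereas the spaces $V_A$ are \emph{contained in} the image of $\Phi$. The
next lemma converts the second kind of condition into the first.

\begin{lemma}\label{force}
Let $W\subset\Q^N$ be a subspace, where $6\mid N$, and put $k=9N$. One can construct
a subspace $E_0\subset\Q^{2k}$ of dimension $k-6$ and an injective linear map
$\iota:W\to E_0^\perp$ with the following property. The balanced $k$-dimensional
subspaces of $\Q^{2k}$ which contain $E_0$ are exactly the spaces
$E_0\oplus\iota(V)$, where $V\subset W$ is balanced of dimension $6$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Divide the coordinates of $\Q^N$ into six blocks of equal size. Let
$U$ be the space of vectors whose coordinate sum vanishes on each block. It is
balanced of dimension $N-6$. In $\Q^{2N}=\Q^N\otimes\Q^2$ put
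\[
W_0=U\otimes(1,-1),\qquad W_1=W_0\oplus\bigl(W\otimes(1,1)\bigr).
\]
The $N$-dimensional subspaces $W'$ with $W_0\subset W'\subset W_1$ are the spaces
$W_0\oplus(V\otimes(1,1))$, where $V\subset W$ and $\dim V=6$. If $\rho_j$ are the
diagonal entries of the projection onto $V$, then those of the projection onto $W'$
are $\frac12(1-\frac6N+\rho_j)$. So $W'$ is balanced if and only if $V$ is.

\emph{Step 2.} Let $S_1,S_2\subset\Q^9$ be the row spaces of the matrices
\[
\left(\begin{smallmatrix}
4&-3&5&0&0&0&0&0&0\\
0&0&0&1&1&0&0&0&0\\
0&0&0&0&0&1&1&0&0\\
0&0&0&0&0&0&0&1&1
\end{smallmatrix}\right),\qquad
\left(\begin{smallmatrix}
8&0&10&0&0&3&3&-3&-3\\
0&6&0&10&0&4&-4&4&-4\\
0&0&0&0&10&5&-5&-5&5\\
0&0&0&0&0&1&1&1&1
\end{smallmatrix}\right).
\]
In each matrix the rows are orthogonal. Their squared lengths are $50,2,2,2$ and
$200,200,200,4$. It follows that the projections onto $S_1$ and $S_2$ have the same
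diagonal
\[
(\delta_1,\dots,\delta_9)
=\bigl(\tfrac{16}{50},\tfrac9{50},\tfrac12,\dots,\tfrac12\bigr).
\]
Let $\Pi\subset\Q^9$ be the plane of the first two coordinates, and let
$h=(\frac35,\frac45,0,\dots,0)$. Then
\begin{equation}\label{plane}
S_1^\perp\cap\Pi=\Q h,\qquad S_2^\perp\cap\Pi=0,\qquad
\tfrac12-\delta_i=\tfrac12h_i^2\quad(1\le i\le9).
\end{equation}
In $\Q^{2k}=\Q^{2N}\otimes\Q^9$ define
\[
C=(W_1\otimes S_1)\oplus(W_1^\perp\otimes S_2),\qquad
E_0=C\oplus(W_0\otimes h),
\]
and $\iota(v)=v\otimes(1,1)\otimes h$. We have $\dim C=8N$, $\dim E_0=k-6$ and
$\iota(W)\perp E_0$. The diagonal entry of the projection onto $C$ at the place
$(j,i)$ is $\delta_i$.

Let $E\supset E_0$ be balanced of dimension $k$, and write $E=C\oplus C'$
orthogonally. The diagonal entry of the projection onto $C'$ at $(j,i)$ is
$\frac12-\delta_i$, which is zero for $i\ge3$. Hence $C'$ lies in
$C^\perp\cap(\Q^{2N}\otimes\Pi)$. By \eqref{plane} this intersection equals
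\[
\bigl(W_1\otimes(S_1^\perp\cap\Pi)\bigr)\oplus
\bigl(W_1^\perp\otimes(S_2^\perp\cap\Pi)\bigr)=W_1\otimes h .
\]
So $E=C\oplus(W'\otimes h)$, with $W_0\subset W'\subset W_1$ and $\dim W'=N$.

For any $E$ of this form, the diagonal entry of its projection at $(j,i)$ is
$\delta_i+\rho_j'h_i^2$, where the $\rho_j'$ are the diagonal entries for $W'$. By
\eqref{plane}, $E$ is balanced if and only if all $\rho_j'=\frac12$. Step 1
completes the proof.
\end{proof}

\subsection{The base associated with a system of equations}

\begin{prop}\label{base}
From $\Sigma$ one can construct a compact simply connected homogeneous space
$F_\Sigma=G/K$ and linearly independent classes
$\omega_1,\dots,\omega_\nu\in H^2(F_\Sigma;\Z)$ with the following property. A
principal $T^6$-bundle over $F_\Sigma$ with linearly independent Euler classes
$e_1,\dots,e_6$ admits a $G$-invariant Einstein metric if and only if
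\[
e_i=\sum_{j=1}^\nu A_{ij}\,\omega_j\qquad(1\le i\le6)
\]
for a rational matrix $A$ such that $V_A$ is balanced.
\end{prop}

\begin{proof}
Apply Lemma \ref{force} to the image $W$ of $\Phi$. Let $F_\Sigma=M_{E_0}$, a torus
bundle over $F_0^k$, so that $H^2(F_\Sigma;\Q)=\Q^{2k}/E_0$. The map $\iota\Phi$
sends the standard basis of $\Q^\nu$ to linearly independent classes in this
quotient. We multiply them by a common positive integer to obtain integral classes
$\omega_j$.

The universal cover of the given bundle is $M_E$, where $E\supset E_0$ is the
preimage of the span of the $e_i$. Here $\dim E=k$. By Theorem \ref{T2} and the
remark after \eqref{metric}, the bundle admits an invariant Einstein metric if and
only if $E$ is balanced. By Lemma \ref{force}, this means that
$E=E_0\oplus\iota(V)$ for a balanced $V\subset W$, which is the stated condition.
\end{proof}

The universal covers of all these bundles are canonical presentations of submersion
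type. They have the same dimension $240k$, the same group $G$, and the same
semisimple part of the isotropy group.

\subsection{Undecidability in a fixed dimension}

\begin{proof}[Proof of Theorem {\rm\ref{T3}}]
By the theorem of Davis, Putnam, Robinson and Matiyasevich (\cite{Ma}) there is a
polynomial $f=\sum c_\mu\mu\in\Z[t_0,\dots,t_m]$, such that $a\in\mathcal S$ if and
only if $f(a,t_1,\dots,t_m)=0$ has an integer solution. Choose $d\ge1$ with
$\deg f\le d$. Besides $z_0$, take one unknown $z_{[\mu]}$ for each monomial $\mu$
of degree at most $d$, including $\mu=1$. Let $\Sigma$ be the system
\[
z_{[\mu]}z_{[\mu']}=z_{[\mu\mu']}z_{[1]}\quad(\deg\mu\mu'\le d),\qquad
\sum_\mu c_\mu z_{[\mu]}=0 .
\]
Put $F=F_\Sigma$. Let $\omega$ and $\omega'$ be the classes $\omega_j$ which belong
to the columns $X_{[1]}$ and $X_{[t_0]}$, and let $\Lambda$ be generated by the
other $\omega_j$. The Euler classes in the theorem are then given by the integer
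matrices $A$ of rank $6$ with
\begin{equation}\label{cols}
X_{[1]}=\ep_1,\qquad X_{[t_0]}=a\,\ep_1 .
\end{equation}

Suppose that one of these bundles admits an invariant Einstein metric. By
Proposition \ref{base} and Lemma \ref{link}(1), $X_{[\mu]}=z_{[\mu]}u_1$ for a
solution $z$. By \eqref{cols} we have $z_{[1]}\ne0$ and $X_{[\mu]}=n_\mu\ep_1$, where
$n_\mu=z_{[\mu]}/z_{[1]}$. Since $A$ is an integer matrix, $n_\mu\in\Z$. The system
$\Sigma$ gives $n_{\mu\mu'}=n_\mu n_{\mu'}$ and $\sum c_\mu n_\mu=0$. As
$n_{t_0}=a$, we obtain $f(a,n_{t_1},\dots,n_{t_m})=0$, so $a\in\mathcal S$.

Conversely, let $t=(a,t_1,\dots,t_m)$ be an integer zero of $f$. Put
$D=\max_\mu|\mu(t)|\ge1$ and $z_{[\mu]}=\mu(t)/D$. Lemma \ref{link}(2) gives an
integer matrix $A$ of rank $6$ which satisfies \eqref{cols} and for which $V_A$ is
balanced. By Proposition \ref{base}, the corresponding bundle admits an invariant
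Einstein metric.

For the last assertion take $\mathcal S$ recursively enumerable but not recursive.
\end{proof}

\begin{remark}
Let $\mathcal S$ be non-recursive. Then the set of
$(e_1,\dots,e_6)\in H^2(F;\Z)^6$ which are linearly independent and define Einstein
bundles is not a finite Boolean combination of linear equations, linear inequalities
and congruences. Indeed, for such a combination it is decidable whether it meets a
given coset of a subgroup, by the decidability of Presburger arithmetic.
\end{remark}

\subsection{Hilbert's tenth problem over $\Q$}
We first record the weak sense in which the classification is finite. As an input
for algorithms, a space $F=G/K$ is given by the structure constants of $\fr g$, a
basis of $\fr k_s$, and a basis $Z_1,\dots,Z_b$ of $\fr z$ as in Subsection 3.1, all
with real algebraic coefficients. Condition $(*)$ is not assumed here.

\begin{prop}\label{tarski}
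From $F$ and $\ell$ one can compute a finite Boolean combination of polynomial
inequalities with integer coefficients, in the entries of an $\ell\times b$ matrix,
with the following property. A rational matrix satisfies it if and only if it has
rank $\ell$ and $M_E$ admits an invariant Einstein metric, where $E$ is its row
space.
\end{prop}

\begin{proof}
Since $H_E$ is connected, $M_E$ admits an invariant Einstein metric if and only if
there are a real number $\lambda$ and a basis of $\fr h_E^\perp$ with two
properties. First, $\ad(\fr h_E)$ acts by skew-symmetric matrices in this basis.
Second, if the basis is declared orthonormal, the quadratic form \eqref{ric} has the
matrix $\lambda I$. This statement and the rank condition form a first order formula
over the real numbers in the entries of the matrix. Its constants are real
algebraic, hence definable. Tarski's quantifier elimination (\cite{Ta}) gives the
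result.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{T4}}]
Choose $d\ge2$ with $\deg f\le d$, and put
$\tilde f(\tau_0,\dots,\tau_m)=\tau_0^d\,f(\tau_1/\tau_0,\dots,\tau_m/\tau_0)$.
Following an idea of R.~Robinson (see \cite[Chapter 7]{Ma}), we consider the
equations
\begin{equation}\label{ell}
\tilde f(\tau_0,\dots,\tau_m)=0,\qquad\tau_0^2+2\eta^2=1 .
\end{equation}
A rational solution has $\tau_0\ne0$, since $\sqrt2$ is irrational, so it gives a
rational zero of $f$. Conversely, let $t$ be a rational zero of $f$. The rational
points
\[
(\tau_0,\eta)=\Bigl(\frac{2\xi^2-1}{2\xi^2+1},\ \frac{2\xi}{2\xi^2+1}\Bigr),
\qquad\xi\in\Q,
\]
satisfy the second equation, and $\tau_0\neq0$ can be made arbitrarily small.
Putting $\tau_i=\tau_0t_i$, we obtain a rational solution of \eqref{ell} with all
coordinates in $[-1,1]$.

Take one unknown $z_{[\mu]}$ for each monomial $\mu$ in $\tau_0,\dots,\tau_m,\eta$ of
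degree at most $d$, this time with $z_{[1]}=z_0$. Let $\Sigma$ consist of the
equations $z_{[\mu]}z_{[\mu']}=z_{[\mu\mu']}z_0$ for $\deg\mu\mu'\le d$, together
with the two equations \eqref{ell}, written as linear equations in the $z_{[\mu]}$.
The solutions of $\Sigma$ are exactly the vectors of monomials in the rational
solutions of \eqref{ell}. By Lemma \ref{link} and Proposition \ref{base}, some
simply connected principal $T^6$-bundle over $F_\Sigma$ admits an invariant Einstein
metric if and only if $f$ has a rational zero. All the constructions are effective.
This proves the first assertion, and it reduces Hilbert's tenth problem over $\Q$ to
the geometric problem.

For the opposite reduction we apply Proposition \ref{tarski} with $\ell=6$. We have
to decide whether a finite Boolean combination of polynomial inequalities has a
rational solution. It can be written with conditions $p=0$ and $p>0$, using only
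``and'' and ``or''. Over $\Q$, the condition $p>0$ is equivalent to the solvability
of $p\,(w_1^2+w_2^2+w_3^2+w_4^2)=1$. Conjunctions and disjunctions of equations are
expressed by sums of squares and by products. We obtain a single polynomial
equation, which has a rational solution if and only if the required bundle exists.
\end{proof}

The dimension obtained in Theorem \ref{T3} is very large, and we have not tried to
reduce it. We do not know whether Theorems \ref{T3} and \ref{T4} hold for circle
bundles, or whether the behaviour in Theorem \ref{T1} occurs in a dimension less
than $20$.

\end{document}
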